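# One measurement on one boundary patch determines a diffusion equation with rough coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a single flux measurement on an arbitrary open boundary patch determines the order of a time-fractional convection–diffusion equation, and its four coefficients up to the natural gauges. The input may be supported in the same patch. The diffusivity is Lipschitz, the density and drift are bounded, and the potential is in $L^p$ with $p>d$. The main step is uniqueness in the local-data Calderón problem at this regularity, in every dimension $d\ge2$.

## 1. Results

Let $\Omega\subset\mathbb R^d$, $d\ge2$, be a bounded connected Lipschitz domain. Let $\Gamma\subset\partial\Omega$ be **any** nonempty open set, and fix $d<p<\infty$. Consider real coefficients
$$\alpha\in(0,2),\qquad \rho\in L^\infty,\quad a\in W^{1,\infty},\quad \mathbf B\in (L^\infty)^d,\quad c\in L^p,$$
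with $\rho$ and $a$ bounded below by positive constants. Put $\mathcal L=-\operatorname{div}(a\nabla)+\mathbf B\cdot\nabla+c$. We study
$$\rho\,\partial_t^\alpha u+\mathcal Lu=0,\qquad u|_{\partial\Omega}=\Phi,\qquad\text{zero initial data},$$
where $\partial_t^\alpha$ is the Caputo derivative. Solutions are defined by Laplace transformation in time, as in [Ki].

Let $H^{1/2}_c(\Gamma)$ be the space of functions in $H^{1/2}(\partial\Omega)$ with compact support in $\Gamma$. Fix $0=t_0<t_1<\dots\to T_0$ and one input
$$\Phi(t,x)=\sum_{k\ge1}\vartheta_k(t)f_k(x),\qquad \sum_k\|\vartheta_k\|_{W^{2,\infty}}\|f_k\|_{H^{1/2}}<\infty .$$
Each $\vartheta_k\not\equiv0$ is smooth and nonnegative, vanishes for $t\le t_{2k-2}$, and is constant for $t\ge t_{2k-1}$. The closed span of the $f_k$ is required to contain $H_c^{1/2}(\Gamma)$. All $f_k$ may be supported in $\Gamma$. The input of [KLLY] has this form, with $\Gamma=\Gamma'_{\rm in}\cap\Gamma_{\rm out}$ in their notation.

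**Theorem 1.** *Suppose two sets of coefficients give $a_1\partial_\nu u_1=a_2\partial_\nu u_2$ on $(0,T_0)\times\Gamma$. Then*
$$\alpha_1=\alpha_2,\qquad \rho_1/a_1=\rho_2/a_2,$$
*and there is a positive $\kappa\in W^{2,p}_{\rm loc}(\Omega)$ such that*
$$a_2^{-1}\mathcal L_2(\kappa v)=\kappa\,a_1^{-1}\mathcal L_1v\qquad(v\in C_c^\infty(\Omega)).\tag{1.1}$$
*If the two sets share any two of $\rho,a,\mathbf B,c$, other than the pair $\{\rho,a\}$, then all their coefficients coincide.*

Write $\Lambda_j$ for the Dirichlet-to-Neumann map $f\mapsto a_j\partial_\nu u$ of $\mathcal L_j$.

**Theorem 2.** *Suppose $0$ is not a Dirichlet eigenvalue of $\mathcal L_1$ or $\mathcal L_2$, and $\langle\Lambda_1f,g\rangle=\langle\Lambda_2f,g\rangle$ for all $f,g\in H^{1/2}_c(\Gamma)$. Then $a_1=a_2$ on $\Gamma$. For each $x_*\in\Gamma$ there are a ball $B_*$ centred at $x_*$ and a positive $\kappa\in W^{2,p}_{\rm loc}(\Omega\cup B_*)$, equal to $1$ on $B_*\setminus\Omega$, for which (1.1) holds. If two of $a,\mathbf B,c$ coincide, so does the third.*

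In particular, data on one patch determine a Lipschitz conductivity, an $L^p$ Schrödinger potential, or a bounded drift.

### Previous results

Kian, Li, Liu and Yamamoto [KLLY, Theorem 2.2] recover two of $\rho,a,c$ when $\mathbf B=0$ and $\alpha$ is known. Their input and observation sets must overlap and **cover the whole boundary**. They also assume $a\in C^1$, $c\ge0$, $\partial\Omega\in C^{1,1}$, and the matching conditions
$$\nabla a_1=\nabla a_2\ \text{ on }\partial\Omega,\qquad |\rho_1-\rho_2|\le C\operatorname{dist}(\cdot,\partial\Omega)^2 .$$
Their Theorem 2.3 recovers $(\alpha,\rho,\mathbf B)$ from the full boundary when $a=1$, $c=0$, and $\mathbf B$ is Hölder of exponent greater than $2/3$. Kian [Ki] also recovers the order, sources and an obstacle, but keeps the covering and matching conditions. Arbitrary patches were known for smooth self-adjoint operators, through the boundary control method [KKL, KLLY, Ki].

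For the elliptic problem, arbitrary patches were treated in the plane for smoother coefficients [IUY], and for the linearized problem [DKSU, BLU]. In dimensions $d\ge3$, the results of [KSU, KS] need geometric conditions, and [UW] recovers a potential near a strictly convex patch in dimension three. The recent preprint [OA] treats arbitrary patches for $C^\infty$ metrics and conductivities in $d\ge3$. As noted in [BLU], it does not cover general zeroth-order terms. For Lipschitz conductivities, uniqueness was known from full data [CR].

### What is new

Theorem 1 contains Theorems 2.2 and 2.3 of [KLLY]. It removes the covering condition, both matching conditions, the sign condition on $c$, and the continuity of $\mathbf B$. It also allows all coefficients to be unknown at once. To my knowledge it is new even for $\alpha=1$, and Theorem 2 is new already for bounded potentials and for Lipschitz conductivities. Section 8 shows that the exceptional pair is necessary, and that the input and observation sets cannot in general be disjoint.

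Several ideas are borrowed. From [OA] I take the transfer of solutions by functionals on shrinking balls, the comparison of degree-raising and degree-lowering operators (see also [PSU]), and the outline of the global continuation. No result of [OA] is used. The input goes back to [AS, KLLY], and the duality argument in Section 6 is a quantitative Runge approximation in the spirit of [RS].

The new ingredients are Propositions 5 and 7. The first is an estimate whose constant involves no derivatives of the coefficients. It is uniform over a family of weights, and this uniformity lets the balls shrink. The second provides the initial small radius.

## 2. Standard tools

Call $Lv=-\Delta v+b\cdot\nabla v+\operatorname{div}(b'v)$, with $b,b'$ bounded, an operator of *class (C)*. This class is closed under transposition. On bounded sets it contains
$$L=-\Delta+b\cdot\nabla+q,\qquad b\in L^\infty,\quad q\in L^p,\tag{2.1}$$
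because $q$ is the divergence of a bounded field.

**(T1) Carleman estimate.** Let $\varphi$ be smooth with $\nabla\varphi\ne0$ near a compact set $K$. Assume that on $K$
$$\varphi''(\nabla\varphi,\nabla\varphi)+\varphi''(\xi,\xi)>0\quad\text{whenever }\xi\perp\nabla\varphi,\ |\xi|=|\nabla\varphi|.\tag{2.2}$$
If $v\in H^1$ is supported in $K$ and $\Delta v=f+\operatorname{div}F$, then for large $k$
$$k^{3/2}\|e^{k\varphi}v\|_2+k^{1/2}\|e^{k\varphi}\nabla v\|_2\le C\big(\|e^{k\varphi}f\|_2+k\|e^{k\varphi}F\|_2\big).$$
This is Hörmander's estimate [H, Ch. 8] with the Sobolev index shifted by one; see also [IP]. Lower-order terms of class (C) are absorbed, also in systems. In particular,
$$\|e^{k\varphi}v\|_{H^1}\le Ck\|e^{k\varphi}Lv\|_{H^{-1}}.$$

**(T2) Propagation of smallness.** Let $O$ be open and connected, and let $O_0,O_1\Subset O$ be nonempty open sets. The usual consequence of (T1) is that solutions of $Lv=0$ satisfy
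$$\|v\|_{H^1(O_1)}\le C\|v\|_{H^1(O_0)}^\theta\|v\|_{H^1(O)}^{1-\theta}.$$
The exponent $\theta\in(0,1)$ depends only on the three sets up to dilation, since the weights do not depend on $L$. In particular, unique continuation holds.

**(T3) Regularity.** Solutions for (2.1) with $L^p$ right side lie in $W^{2,p}_{\rm loc}\subset C^{1,1-d/p}_{\rm loc}$, with the usual interior estimates.

**(T4) Runge approximation.** Let $O$ be a bounded connected open set, and suppose (2.1) has an inverse $G:H^{-1}(O)\to H_0^1(O)$. Let $B\Subset O$ be a ball, and let $O_0\subset O\setminus\overline B$ be nonempty and open. Then the functions $Gf$, $f\in C_c^\infty(O_0)$, approximate every $H^1(B)$ solution in $L^2(B)$.

Indeed, if $g\in L^2(B)$ annihilates them, then $G^tg$ vanishes on $O_0$, hence outside $B$. So $G^tg\in H^1_0(B)$, and $g$ annihilates all solutions.

On a small ball, solutions with affine boundary values are $C^1$-close to those affine functions after rescaling. Hence, for any nonempty open $O_0$, the 1-jets of the functions $Gf$ at any point of $O$ fill $\mathbb R^{1+d}$.

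## 3. A model estimate

In Sections 3 and 4, constants depend only on $d$, and $\delta>0$ is a sufficiently small dimensional constant.

Let $\mathcal H_\ell$ be the space of harmonic polynomials in $z\in\mathbb R^d$ that are homogeneous of degree $\ell$. Give it the inner product $(P,Q)=P(\partial)Q$, with norm $|P|$. Put $A_j=\partial_{z_j}$. For $\ell\ge1$ put $\nu=\nu_\ell=\ell+d/2-1\ge\ell$. For $P,Q\in\mathcal H_\ell$,
$$A_j^*P=z_jP-\frac{|z|^2}{2\nu}A_jP,\tag{3.1}$$
$$(A_j^*P,A_i^*Q)=\delta_{ij}(P,Q)+(A_iP,A_jQ)-\nu^{-1}(A_jP,A_iQ).\tag{3.2}$$
The first formula is the harmonic projection of $z_jP$. The second follows by applying $A_i$.

Euler's identity gives $\sum_j|A_jP|^2=\ell|P|^2$. Hence
$$\ell|P|^2\le\sum_j|A_j^*P|^2\le(\ell+d)|P|^2 .$$
Let $\lambda_\ell$ be the squared norm of $A_1$ on $\mathcal H_\ell$. Then $\lambda_1=1$, and (3.2) gives $\lambda_{\ell+1}=1+(1-\nu_\ell^{-1})\lambda_\ell$. Since $\lambda_2=2-2/d$, induction yields
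$$\lambda_\ell\le\tfrac23\nu_\ell\qquad(\ell\ge2).\tag{3.3}$$

A smooth function $\varepsilon=e^{-\psi}$ on a ball $U'$ is an *admissible radius* if
$$\psi''\ge I,\qquad \varepsilon\le\delta,\qquad|\partial^\gamma\psi|\le\varepsilon^{-1/20}\quad(1\le|\gamma|\le4).$$
Fix such a radius and an integer $N\ge20$. Define
$$n_m=2m+d+2,\qquad \pi_{m,\ell}=\prod_{i=0}^{\ell-1}n_{m+i},\qquad \omega_\ell^2=\frac{\pi_{N,\ell-1}}{\ell},\qquad\beta_\ell=\frac{\omega_{\ell+1}}{\omega_\ell}.$$
Then $\beta_\ell^2=n_{N+\ell-1}\,\ell/(\ell+1)$ is increasing in $\ell$ and comparable to $N+\ell$.

For a sequence $P=(P_\ell)_{\ell\ge1}$ of functions $P_\ell:U'\to\mathcal H_\ell$, put $v_\ell=\omega_\ell\varepsilon^{-\ell}P_\ell$. Define, pointwise in $y\in U'$,
$$\|P\|_*^2=\varepsilon^2\sum_\ell|v_\ell|^2,\qquad X^2=\sum_\ell\beta_\ell^2\big(\varepsilon^{1/2}|\nabla_y v_\ell|^2+\ell^2|v_\ell|^2\big),$$
$$(\mathcal QP)_\ell=\Delta_yP_\ell+2\sum_jA_j^*\partial_{y_j}P_{\ell-1},\qquad P_0=0.$$

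**Lemma 3.** *For finite sequences with $P_\ell\in C_c^\infty(U';\mathcal H_\ell)$,*
$$\int X^2\,dy\le C\int\|\mathcal QP\|_*^2\,dy .$$

*Proof.* Norms and inner products in this proof are those of $L^2(dy)$, except where an integral sign appears or a statement is called pointwise. Let $Z_\ell=\nabla-\ell\nabla\psi$ and $Y_\ell=\nabla+\ell\nabla\psi$, so that $Z_{\ell,j}^*=-Y_{\ell,j}$. Put
$$S_\ell=\varepsilon Z_\ell^2v_\ell,\qquad T_\ell=2\beta_\ell A^*\!\cdot Z_\ell v_\ell,\qquad S'_\ell=\varepsilon Y_\ell^2v_\ell,\qquad T'_\ell=-2\beta_{\ell-1}A\cdot Y_\ell v_\ell,$$
with the conventions $T_0=T_1'=0$. Then
$$\int\|\mathcal QP\|_*^2=\sum_{\ell\ge1}\|S_\ell+T_{\ell-1}\|^2.$$
Subtracting $\sum_{\ell\ge1}\|S'_\ell+T'_{\ell+1}\|^2$ shows that this is at least
$$\sum_\ell\big(\|T_\ell\|^2-\|T'_\ell\|^2\big)+\sum_\ell\big(\|S_\ell\|^2-\|S'_\ell\|^2\big)+2\sum_\ell\big[(S_{\ell+1},T_\ell)-(T'_{\ell+1},S'_\ell)\big].\tag{3.4}$$

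*The first sum.* Fix $\ell$ and drop it from the notation. Since $[Z_i^*,Z_j]=2\ell\psi_{ij}$,
$$\|A^*\!\cdot Zv\|^2=\sum_{i,j}(A_j^*Y_iv,A_i^*Y_jv)+2\ell\sum_{i,j}(\psi_{ij}A_j^*v,A_i^*v).$$
The last term is at least $2\ell^2\|v\|^2$. By (3.2) and $\beta_{\ell-1}\le\beta_\ell$,
$$\|T_\ell\|^2-\|T_\ell'\|^2\ge4\beta_\ell^2\Big(\int\mathcal C(Yv)+2\ell^2\|v\|^2\Big),$$
where, pointwise for $f\in\mathcal H_\ell^d$,
$$\mathcal C(f)=|f|^2-\nu^{-1}\sum_{i,j}(A_jf_i,A_if_j)+\mathbf 1_{\ell=1}|A\cdot f|^2 .$$
The double sum has modulus at most $\ell|f|^2$. So $0\le\mathcal C(f)\le C|f|^2$ pointwise.

If $f=\nabla V$ with $V$ compactly supported, the double sum integrates to $\|A\cdot\nabla V\|^2$. By Plancherel's theorem and rotation invariance, this is at most $\lambda_\ell\|\nabla V\|^2$. Thus
$$\int\mathcal C(\nabla V)\ge\tfrac13\|\nabla V\|^2 .$$
This uses (3.3) when $\ell\ge2$, and $\nu\ge1$ when $\ell=1$.

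Now $\varepsilon^{1/4}Yv=\nabla(\varepsilon^{1/4}v)+(\ell+\frac14)\varepsilon^{1/4}v\nabla\psi$. Therefore
$$\int\mathcal C(Yv)\ge\int\mathcal C(\varepsilon^{1/4}Yv)\ge\tfrac1{12}\|\varepsilon^{1/4}\nabla v\|^2-C\delta^{2/5}\ell^2\|v\|^2 .$$
So the first sum in (3.4) is at least $C^{-1}\int X^2$.

*The other two sums.* Their terms are
$$\big((Y_\ell^2\varepsilon^2Z_\ell^2-Z_\ell^2\varepsilon^2Y_\ell^2)v_\ell,\,v_\ell\big)$$
and
$$4\beta_\ell\sum_j\big((Z_\ell^2\varepsilon Y_{\ell+1,j}-Y_{\ell,j}\varepsilon Z_{\ell+1}^2)A_jv_{\ell+1},\,v_\ell\big).$$
Give $\nabla$ and $\ell$ order one each. In both differences the top-order terms cancel. The first operator is also odd in $\ell$, so it is $\ell$ times an operator of order two. The second operator has order two.

Integrate once by parts in the terms with two derivatives. Every coefficient is then $\varepsilon$ or $\varepsilon^2$ times a polynomial of degree at most four in the $\partial^\gamma\psi$, $1\le|\gamma|\le4$. It is therefore $O(\varepsilon^{4/5})$. Since $\ell\le C\beta_\ell^2$ and $\|A_j\|\le C\beta_\ell$ on $\mathcal H_{\ell+1}$, both sums are bounded in modulus by
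$$C\sum_\ell\beta_\ell^2\int\varepsilon^{4/5}\big(|\nabla v_\ell|^2+\ell^2|v_\ell|^2\big)\le C\delta^{3/10}\int X^2.$$
This is absorbed when $\delta$ is small. ∎

## 4. Functionals on solutions of a rough equation

### Weighted spaces

Let $\varpi_m$ be the probability density proportional to $(1-|z|^2)_+^m$. Write $\|F\|_m$ and $\langle\cdot,\cdot\rangle_m$ for the norm and inner product of $L^2(\varpi_m)$. Direct calculation gives
$$\nabla\varpi_{m+1}=-n_mz\,\varpi_m,\qquad\Delta\varpi_{m+2}=n_mn_{m+1}(\varpi_m-\varpi_{m+1}).\tag{4.1}$$
For $P\in\mathcal H_\ell$, Hobson's formula $P(\partial)f(|z|^2)=2^\ell f^{(\ell)}(|z|^2)P$ gives
$$P(-\partial)\varpi_{m+\ell}=\pi_{m,\ell}P\varpi_m,\qquad\|P\|_m^2=\frac{|P|^2}{\pi_{m,\ell}},\qquad\|\nabla P\|_m^2=\frac{\ell|P|^2}{\pi_{m,\ell-1}}.\tag{4.2}$$
Let $\Pi_m$ be the orthogonal projection of $L^2(\varpi_m)$ onto harmonic functions. When a gradient norm is used, functions are taken modulo constants.

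**Lemma 4.** *There are right inverses $\mathcal R_m$ of $\Delta$ with $\Pi_m\mathcal R_m=0$ such that, for $N\ge20$ and $|m-N|\le5$,*
$$\|\Pi_mF\|_N\le C\|F\|_N,\qquad\|\nabla\Pi_mF\|_N\le C\|\nabla F\|_N,\qquad\|\nabla\mathcal R_mF\|_N\le C\|F\|_N .$$

*Proof.* Spherical harmonics are orthogonal in all these norms. So for the first two bounds it suffices to take $F=f(|z|)P$ with $P\in\mathcal H_\ell$. Then $\Pi_mF=\lambda P$, where
$$\lambda=\frac{\langle F,P\rangle_m}{\|P\|_m^2}=\frac{\langle\nabla F,\nabla P\rangle_{m+1}}{\|\nabla P\|_{m+1}^2}.$$
The second formula holds for $\ell\ge1$, by (4.1). Apply Cauchy–Schwarz with $\varpi_m^2\le C\varpi_N\varpi_{2m-N}$, and likewise with $m+1$ in place of $m$. The two bounds follow from (4.2) and $\pi_{m,\ell}/\pi_{N,\ell}\asymp(1+\ell/N)^{m-N}$.

For a polynomial $F$, let $\mathcal R_mF$ be the polynomial $u$ with $\Delta u=F$ and $\Pi_mu=0$. Since $\mathcal R_m=(1-\Pi_m)\mathcal R_{N-1}$, we need only treat $m=N-1$. With $s=1-|z|^2$, the operators
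$$u\mapsto-s^{-m}\operatorname{div}(s^{m+1}\nabla u),\qquad u\mapsto s^{-m}\Delta(s^{m+2}\Delta u)$$
are symmetric in $L^2(\varpi_m)$. Both preserve each space $\{Q(|z|^2)P:\deg Q\le j\}$. So the orthogonal polynomials with leading terms $|z|^{2j}P$ diagonalize both.

Put $\sigma=2j(2j+2\ell+d-2)$. The leading terms show that the two eigenvalues are
$$\sigma+2(m+1)(\ell+2j)\qquad\text{and}\qquad\sigma(2j+2m+2)(2j+2m+2\ell+d).$$
For $j\ge1$ the first is at most $(m+2)\sigma$, hence at most the second. Thus $\Pi_mu=0$ implies $\int|\nabla u|^2s^N\le\int|\Delta u|^2s^{N+1}$. Extend $\mathcal R_m$ by density. ∎

If $|b|\le\delta$ on the unit ball, the Neumann series defines
$$E=(1-\mathcal R_N\,b\cdot\nabla)^{-1},\qquad\|E-1\|\le C\delta,\tag{4.3}$$
in both norms $\|\nabla\cdot\|_N$ and $\|\nabla\cdot\|_{N+4}$. It maps harmonic functions bijectively onto solutions of $\Delta u=b\cdot\nabla u$, with inverse $\Pi_N$.

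### The main estimate

Let $\varepsilon$ be an admissible radius on $U'$, and let $b$ be measurable on $\mathbb R^d$ with $|b|\le\delta$. Put
$$B_y=B(y,\varepsilon(y)),\qquad\|F\|_{y,N}=\|F(y+\varepsilon(y)\,\cdot)\|_N .$$
For a scalar or vector valued linear functional $\mu$, define
$$|\mu|_{y,N}=\sup\big\{|\mu(u)|:\ \Delta u=b\cdot\nabla u\text{ in }B_y,\ \|\nabla u\|_{y,N}\le1\big\}.$$

**Proposition 5.** *Let $\mu_y(u)=\int K(y,x)u(x)\,dx$. Assume that $K$ is smooth in $y$ with values in $L^2(dx)$, is compactly supported in $\{y\in U',\,x\in B_y\}$, and satisfies $\int K\,dx=0$. Then*
$$\int\big(\varepsilon^{-2}|\mu_y|_{y,N}^2+|\nabla_y\mu_y|_{y,N}^2\big)\,dy\le C\int|\Delta_y\mu_y|^2_{y,N}\,dy,$$
*with $C$ independent of $N\ge20$, $\varepsilon$ and $b$.*

*Proof.* **Step 1: reduction to smooth data.** After rescaling $B_y$ to the unit ball, the norm of $\mu$ on solutions is comparable to the norm of $\mu\circ E$ on harmonic functions. Let smooth fields bounded by $\delta$ converge to $b$ almost everywhere. The adjoints of the corresponding operators (4.3) converge strongly, so the functionals $\mu\circ E$ converge in norm. By dominated convergence we may assume that $b$ is smooth. Mollifying in $x$, we may also assume that $K$ is smooth.

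**Step 2: representation.** Put $M_mu(x,t)=\int u(x+tz)\varpi_m(z)\,dz$. Below, $\partial$ acts in $x$, and all expressions are then evaluated at $(x,t)=(y,\varepsilon(y))$. Let $\tilde u(z)=u(y+\varepsilon z)$. By (4.2), for $Q\in\mathcal H_\ell$,
$$Q(\partial)M_{m+\ell}u=\varepsilon^{-\ell}\big(Q,(\Pi_m\tilde u)_\ell\big),\tag{4.4}$$
where the subscript $\ell$ denotes the component of degree $\ell$.

Write $\langle P\rangle=\sum_{\ell\ge1}P_\ell(\partial)M_{N+\ell}$. By (4.2)–(4.4), every bounded functional on solutions modulo constants has this form, and
$$|\langle P\rangle|_{y,N}\asymp\|P\|_* .\tag{4.5}$$
Define $P(y)$ by requiring $\mu_y=\langle P(y)\rangle$ on solutions, and use the notation of Section 3.

After rescaling, $\mu_y\circ E$ is smooth in $y$ as a functional for the norm $\|\nabla\cdot\|_{N+4}$. So $\sum_\ell\ell^4|\partial_y^\gamma v_\ell|^2$ is bounded for every $\gamma$. Hence $\int X^2<\infty$, and Lemma 3 extends to $P$ by truncation.

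Next put $[\![Q]\!]^2=\sum_{\ell\ge0}\pi_{N,\ell}\varepsilon^{-2\ell}|Q_\ell|^2$. Then
$$[\![P]\!]^2=\sum_\ell\ell\,n_{N+\ell-1}|v_\ell|^2\le CX^2.$$
For any smooth $F$, (4.4) and Lemma 4 give
$$\Big|\sum_\ell Q_\ell(\partial)M_{N+\ell+i}F\Big|\le C[\![Q]\!]\,\|F\|_{y,N}\qquad(i=0,1).\tag{4.6}$$
We also have
$$\Big|\sum_\ell\frac{\varepsilon}{n_{N+\ell}}P_\ell(\partial)\partial_jM_{N+\ell+1}F\Big|\le C[\![P]\!]\,\|F\|_{y,N}.\tag{4.7}$$
To prove this, let $H=\sum\pi_{N,\ell}\varepsilon^{-\ell}P_\ell$. The sum in (4.7) equals
$$n_N^{-1}\int H\,\partial_j\tilde F\,\varpi_{N+1}=\int\tilde F\,\big(z_jH\varpi_N-n_N^{-1}\partial_jH\,\varpi_{N+1}\big).$$
By (4.2), $\|H\|_N=[\![P]\!]$ and $\|\nabla H\|_{N+2}^2\le n_Nn_{N+1}\|H\|_N^2$. Cauchy–Schwarz gives (4.7).

**Step 3: differentiation.** Fix $y$. Solutions defined near $\overline{B_y}$ are dense among solutions on $B_y$. Indeed, apply (4.3) on slightly larger concentric balls to harmonic polynomials. This approximates every solution with relative error at most $C\delta<1/2$, and a subspace with that property is dense.

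Let $u$ be a solution near $\overline{B_y}$, and put $F=\Delta u$. Then $\|F\|_{y,N}\le\delta\|\nabla u\|_{y,N}$. Since $u$ is smooth, its spherical harmonic components decay rapidly, and we may differentiate $\langle P(y)\rangle u$ termwise. From (4.1),
$$\partial_tM_mu=\frac t{n_m}M_{m+1}F,\qquad M_mu-M_{m+1}u=\frac{t^2}{n_mn_{m+1}}M_{m+2}F,$$
$$\partial_t^2M_mu=M_mF-(1-n_m^{-1})M_{m+1}F .$$
Write $m=N+\ell$, $P_\ell^+=A^*\!\cdot\nabla_yP_\ell$ and $P_\ell^-=A\cdot\nabla_yP_\ell$. The chain rule and (3.1) give
$$\begin{aligned}\Delta_y\mu_y(u)-\langle\mathcal QP\rangle u=\sum_\ell\Big[&\frac{2\varepsilon^2}{n_mn_{m+1}}P_\ell^+(\partial)M_{m+2}F+\frac1{\nu_\ell}P_\ell^-(\partial)M_mF\\
&+\frac\varepsilon{n_m}\big(2\nabla\varepsilon\cdot\nabla_yP_\ell+(\Delta\varepsilon)P_\ell\big)(\partial)M_{m+1}F\\
&+P_\ell(\partial)\big((1+|\nabla\varepsilon|^2)M_mF-|\nabla\varepsilon|^2(1-n_m^{-1})M_{m+1}F\big)\\
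&+\frac{2\varepsilon}{n_m}P_\ell(\partial)\,\nabla\varepsilon\cdot\nabla M_{m+1}F\Big].\end{aligned}$$

We have $\nabla_yP_\ell=\omega_\ell^{-1}\varepsilon^\ell Z_\ell v_\ell$ and $|P_\ell^\pm|^2\le C\ell|\nabla_yP_\ell|^2$. Hence each of the three coefficient sequences containing $\nabla_yP$ satisfies
$$[\![\,\cdot\,]\!]^2\le C\varepsilon^2\sum_\ell|Z_\ell v_\ell|^2\le CX^2.$$
The other coefficient sequences in the first three lines are bounded by $C[\![P]\!]$. Apply (4.6) to those lines and (4.7) to the last. The right side is at most $C\delta X\|\nabla u\|_{y,N}$. By (4.5),
$$\|\mathcal QP\|_*\le C|\Delta_y\mu_y|_{y,N}+C\delta X .$$
Lemma 3 and absorption now give $\int X^2\le C\int|\Delta_y\mu_y|_{y,N}^2$.

Finally, $|\mu_y|_{y,N}\le C\varepsilon X$ by (4.5). Also
$$\partial_{y_j}\mu_y(u)=\langle\partial_{y_j}P\rangle u+\sum_\ell P_\ell(\partial)\Big(M_m\partial_ju+\frac{\varepsilon\,\partial_j\varepsilon}{n_m}M_{m+1}F\Big),$$
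so (4.5) and (4.6) give $|\nabla_y\mu_y|_{y,N}\le CX$. ∎

## 5. A correspondence of small reach is the identity

Let $\mathcal V$ be a linear space of pairs $(u_1,u_2)$ of functions. Its *reach* $r(y)$ at $y$ is the infimum of those $r$ for which there are a neighbourhood $O$ of $y$ and a constant $C$ with
$$\|u_2\|_{L^2(O)}\le C\|u_1\|_{L^2(B(y,r))}\qquad\text{for all }(u_1,u_2)\in\mathcal V .$$

**Proposition 6.** *Let $U$ be a ball centred at $0$, let $D$ be a closed ball with $0\in\partial D$, and let $\Theta>0$. There is $r_0=r_0(U,D,\Theta)>0$ with the following property. Let $|b_j|\le\Theta$, and let $\mathcal V$ be a linear space of pairs of solutions of $\Delta u_j=b_j\cdot\nabla u_j$ in $U$. Assume:*

1. *$(1,1)\in\mathcal V$, and $u_1=u_2$ on $U\setminus D$ for every pair;*
2. *on every ball $B\Subset U$, first components approximate all $H^1(B)$ solutions of the first equation in $L^2(B)$;*
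3. *$r(y)\le r_0$ on $\frac12U$.*

*Then all pairs satisfy $u_1=u_2$ on a common neighbourhood of $0$.*

*Proof.* Dilate so that $|b_j|\le\delta$, and extend $b_1$ by zero. Rotate so that $D\subset\{y_1\le0\}$. Choose a ball $U'\Subset\frac12U\cap B(0,1)$ centred at $0$. Choose $\chi\in C_c^\infty(U';[0,1])$ equal to $1$ near $0$. The compact set
$$\Sigma=D\cap\operatorname{supp}\chi\cap\operatorname{supp}(1-\chi)$$
lies in $\{y_1\le-2h\}$ for some $h>0$. For $t\ge0$ put
$$g_t(s)=\int_0^te^{\tau s}\,d\tau,\qquad\varepsilon_t(y)=\exp\big(-C_*-\tfrac12|y|^2-g_t(y_1+h)\big).$$

Restricting the integral that defines $g_t^{m+1}$ to a simplex shows $0\le g_t^{(m)}\le m!\,g_t^{m+1}$. So for one large $C_*$, every $\varepsilon_t$ is admissible on $U'$, and all the balls $B(y,\varepsilon_t(y))$ lie in a compact subset of $U$.

Let $\varepsilon_*=e^{-C_*-1-1/h}$. Then $\varepsilon_0\ge\varepsilon_*$ on $U'$, and $\varepsilon_t\ge\varepsilon_*$ on $\Sigma$ for all $t$. Set $r_0=\varepsilon_*/10$. Consider the statement
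$$(H_t)\qquad r(y)<\varepsilon_t(y)\quad\text{on }\operatorname{supp}\chi .$$
It holds for $t=0$. Assume it for some $t$, and use Section 4 with $\varepsilon=\varepsilon_t$ and $b=b_1$.

**Step 1: a uniform bound.** By $(H_t)$ and (T3), each point of $\operatorname{supp}\chi$ has a neighbourhood $O$ and a ball $B'$ with $O\Subset B'\Subset B_y$ for $y\in\overline O$, such that
$$\|u_2-u_1\|_{W^{2,p}(O)}\le C\|u_1\|_{L^2(B')} .$$
By assumption 2, the map $u_1\mapsto u_2-u_1$ extends to a map $u\mapsto w_u$ on local solutions. If $u$ is a solution in $B_y$, the germ of $w_u$ at $y$ does not depend on these choices, because $u$ can be approximated on every smaller concentric ball. We have $w_1=0$, $w_u=0$ outside $D$, and
$$\Delta(\chi w_u)=b_2\cdot\nabla(\chi w_u)+\chi(b_2-b_1)\cdot\nabla u+[\Delta-b_2\cdot\nabla,\chi]w_u .\tag{5.1}$$
Put $\mu_y(u)=\chi(y)w_u(y)$.

The interior gradient estimate bounds $|\nabla u(y)|^2$ by $C$ times the mean of $|\nabla u|^2$ over $B(y,\varepsilon/8)$. The commutator in (5.1) vanishes outside $\Sigma$. For $y\in\Sigma$, assumption 3, compactness and Poincaré's inequality give
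$$|w_u(y)|+|\nabla w_u(y)|\le C\|\nabla u\|_{L^2(B(y,\varepsilon_*/8))}.$$
Also $\varpi_N\ge C^{-1}(63/64)^N$ on $|z|\le1/8$. So the last two terms of (5.1) are bounded at $y$ by $C(64/63)^{N/2}\|\nabla u\|_{y,N}$, with $C$ independent of $t$ and $N$.

By the Riesz theorem and a partition of unity, $\mu_y$ has a kernel that is continuous in $y$ with values in $L^2$, compactly supported in $\{x\in B_y\}$, and of mean zero. Proposition 5 applies to its mollifications $\mu_y^\tau$ in $y$.

For fixed $t$ and $N$, the functions $w_u$, $\nabla w_u$ and $\nabla u$ are bounded and equicontinuous near $y$ when $\|\nabla u\|_{y,N}\le1$, uniformly in $y$. So $\mu^\tau$ and $\nabla\mu^\tau$ converge in norm as $\tau\to0$. Moreover, (5.1) gives, uniformly in $y$,
$$|\Delta\mu^\tau_y|_{y,N}\le\delta|\nabla\mu_y|_{y,N}+C(64/63)^{N/2}+o(1).$$
Pass to the limit and absorb the gradient term. We obtain
$$\int\varepsilon_t^{-2}|\mu_y|_{y,N}^2\,dy\le C(64/63)^N\qquad(N\ge20),\tag{5.2}$$
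with $C$ independent of $t$ and $N$.

**Step 2: the reach improves.** Let
$$\sigma_N^2=\max_{|z|\ge1/4}\varpi_N\asymp N^{d/2}(15/16)^N.$$
Since $\frac{15}{16}\cdot\frac{64}{63}<1$, (5.2) shows that
$$\mathfrak m(y)=\sum_{N\ge20}\sigma_N\varepsilon_t^{-1}|\mu_y|_{y,N}$$
belongs to $L^2(U')$.

Fix $y$ with $\mathfrak m(y)<\infty$, and a pair in $\mathcal V$. Rescale $B_y$ to the unit ball, and denote the rescaled $u_1$ and drift by $u$ and $b$. Take $\zeta\in C_c^\infty(B(0,1/3))$ equal to $1$ on $B(0,1/4)$. Put
$$F=[\Delta-b\cdot\nabla,\zeta]u,\qquad u^N=\zeta u-(1-\mathcal R_Nb\cdot\nabla)^{-1}\mathcal R_NF .$$
Each $u^N$ is a solution in the unit ball. Let $I=\|u\|_{L^2(B(0,1/2))}$. Caccioppoli's inequality gives $\|F\|_N\le C\sigma_NI$. Since $\varpi_{N+1}\le C\varpi_N$,
$$\|\nabla u^{20}\|_{20}\le CI,\qquad\|\nabla(u^{N+1}-u^N)\|_{N+1}\le C\sigma_{N+1}I,\qquad\|\nabla(u-u^N)\|_N\le C_u\sigma_N .$$
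The last bound gives $\mu_y(u^N)\to\mu_y(u)$. The first two then give $|\mu_y(u)|\le C\mathfrak m(y)I$.

Square this and integrate over a small neighbourhood of a point near which $\chi=1$. It follows that $r\le\varepsilon_t/2$ at that point. On $\Sigma$ we have $r\le r_0\le\varepsilon_t/2$, and outside $D$ we have $r=0$. Thus $(H_t)$ implies $r\le\varepsilon_t/2$ on $\operatorname{supp}\chi$.

**Step 3: conclusion.** The function $\log\varepsilon_t(y)$ is uniformly continuous on $[0,T]\times U'$ for every $T$. So Step 2 gives $(H_t)$ for all $t$. By (5.2) with $N=20$, for each pair the integral
$$\int\varepsilon_t^{-2}\chi^2|u_2-u_1|^2\,dy$$
is bounded in $t$. On $\{y_1>-h\}$ we have $\varepsilon_t\le e^{-t}$. Hence $\chi(u_2-u_1)=0$ there. ∎

## 6. Equal Green operators give small reach

Put $\mathbf e=d^{-1/2}(1,\dots,1)$ and $\iota(x)=(x-\mathbf e)/|x-\mathbf e|^2$. Fix $c_0\in(0,1/4)$ such that $|\iota_i|\ge1/(2\sqrt d)$ on $B(0,c_0)$ for all $i$.

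**Proposition 7.** *For each $r_0\in(0,1/4)$ there is $R_0(d,r_0)$ with the following property. Let $R\ge R_0$ and $W=B(R\mathbf e,R)$. Let $\mathcal O\supset\overline{B(0,2R)}$ be bounded, open and connected. Let $L_1,L_2$ be of class (C), with inverses $G_j:H^{-1}(\mathcal O)\to H^1_0(\mathcal O)$. Assume*
$$L_1=L_2\text{ on }W,\qquad G_1f=G_2f\text{ on }W\quad\text{for all }f\in C_c^\infty(W).\tag{6.1}$$
*Then the pairs $(G_1f,G_2f)$ with $f\in C_c^\infty\big(W\setminus\overline{B(0,1/2)}\big)$ have reach at most $r_0$ on $B(0,c_0)$.*

*Proof.* Take a smooth cutoff $0\le\zeta_0\le1$ that vanishes on $B(\mathbf e,1/4)$ and equals $1$ outside $B(\mathbf e,1/2)$. Let $\phi$ be any of the $2d$ functions $\pm\zeta_0\iota_i$. Then $|\phi|\le4$.

Fix a small $\eta=\eta(d,r_0)>0$. Put $\varrho=1+1/\eta$ and $\mathcal O_r=\mathcal O\setminus\overline{B(0,r)}$. Thus $|\iota|<\eta$ on $\mathcal O_\varrho$. Constants $C$ may depend on $\eta$, $R$, $\mathcal O$ and the operators, but not on $k$.

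**Step 1: a weighted estimate with small exponential loss.** Let $L$ be one of $L_j,L_j^t$. We claim that, for $R\ge R_0$, $v\in H_0^1(\mathcal O)$ and $k\ge1$,
$$\|e^{k\phi}v\|_{H^1}\le Ce^{C_0\eta k}J,\qquad J=\|e^{k\phi}Lv\|_{H^{-1}}+\|e^{k\phi}v\|_{H^1(W)},\tag{6.2}$$
where $C_0$ is an absolute constant.

Suppose first that $Lv=0$ in $\mathcal O_r$, where $4r\le R$. Take $\zeta$ equal to $0$ on $B(0,2r)$ and to $1$ outside $B(0,3r)$. The identity $\zeta v=L^{-1}[L,\zeta]v$ bounds $\|v\|_{H^1(\mathcal O_{4r})}$ by the $H^1$ norm on $2r<|x|<3r$. The annulus $r<|x|<4r$ compactly contains $B(2r\mathbf e,r/2)\subset W$. So (T2) gives
$$\|v\|_{H^1(\mathcal O_{4r})}\le C\|v\|_{H^1(W\cap\mathcal O_r)}^\theta\|v\|_{H^1(\mathcal O_r)}^{1-\theta},\qquad\theta=\theta(d).$$
Choose $n$ with $(1-\theta)^n\le\eta$, and set $R_0=4^n\cdot2\varrho$. Iterating $n$ times, we find that if $Lv=0$ in $\mathcal O_{2\varrho}$, then
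$$\|v\|_{H^1(\mathcal O_R)}\le C\|v\|_{H^1(W\cap\mathcal O_{2\varrho})}^{1-\eta}\|v\|_{H^1(\mathcal O)}^\eta .\tag{6.3}$$

For general $v$, let $v'=L^{-1}(\zeta Lv)$, where now $\zeta=0$ on $B(0,\varrho)$ and $\zeta=1$ on $\mathcal O_{2\varrho}$. Then
$$\|v'\|_{H^1}+\|v\|_{H^1(W\cap\mathcal O_{2\varrho})}\le Cke^{\eta k}J,\qquad\|v\|_{H^1}\le C\|Lv\|_{H^{-1}}\le Ce^{5k}J .$$
Applying (6.3) to $v-v'$ gives
$$\|e^{k\phi}v\|_{H^1(\mathcal O_R)}\le Ce^{8\eta k}J.$$

On $K=\overline{B(0,2R)}\setminus B(\mathbf e,1/2)$, the function $\phi$ is a linear function composed with a conformal map. The left side of (2.2) therefore vanishes for $\phi$, since its vanishing is conformally invariant. So $\varphi=\phi+\eta\phi^2$ satisfies (2.2), and $|\varphi-\phi|\le4\eta$ on $K$.

Apply (T1) to $\zeta v$, with $\zeta$ supported in $K$ and equal to $1$ near $\overline{B(0,R)}\setminus B(\mathbf e,1)$. Both $(1-\zeta)v$ and $[L,\zeta]v$ vanish outside $W\cup\mathcal O_R$, where $v$ is already controlled. This proves (6.2) for large $k$. For bounded $k$ it follows from the invertibility of $L$.

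**Step 2: transfer of adjoint solutions.** Fix $y\in B(0,c_0)$. Let $g\in L^2$ be supported in $O=\{|\iota-\iota(y)|<\eta\}$. Apply (6.2) for $L_2$ and the Hahn–Banach theorem to the functional $v\mapsto\langle g,v\rangle$. This gives $V_k\in H_0^1(\mathcal O)$ such that
$$\|e^{-k\phi}V_k\|_{H^1}\le Ce^{k((C_0+1)\eta-\phi(y))}\|g\|_2,$$
and such that the functional $g_k=g-L_2^tV_k$ depends only on $v|_W$.

Put $z_k=G_1^tg_k$. By (6.1),
$$z_k=G_2^tg_k=G_2^tg-V_k\quad\text{on }W .$$
So $z_{k+1}-z_k$ equals $V_k-V_{k+1}$ on $W$, and
$$L_1^t(z_{k+1}-z_k)=L_2^t(V_k-V_{k+1}).$$
Now (6.2) for $L_1^t$ and $-\phi$ yields
$$\|e^{-k\phi}(z_{k+1}-z_k)\|_{H^1}\le Ck^2e^{k((2C_0+1)\eta-\phi(y))}\|g\|_2 .$$

Let $C_1=2C_0+2$ and $\mathcal O^\phi=\{x\in\mathcal O:\phi(x)<\phi(y)-C_1\eta\}$. In $H^1(\mathcal O^\phi)$, the sequence $V_k$ tends to $0$ and $z_k$ converges to a limit $z^\phi$. This limit satisfies
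$$L_1^tz^\phi=0,\qquad z^\phi=G_2^tg\ \text{ on }W\cap\mathcal O^\phi,\qquad\|z^\phi\|_{H^1}\le C\|g\|_2 .$$

**Step 3: gluing.** The inversion $\iota$ maps $\mathcal O'=\mathcal O\setminus\overline{B(\mathbf e,1/2)}$ onto $B(0,2)\setminus K'$. Here $K'$ is a compact subset of $B(0,\eta)$ with connected complement.

The sets $\mathcal O^\phi\cap\mathcal O'$ correspond to coordinate half-spaces, and opposite half-spaces are disjoint. By the choice of $c_0$, for small $\eta$ each half-space either contains $\overline{B(0,\eta)}$ or misses it. Hence every component of the intersection of $B(0,2)\setminus K'$ with two of these half-spaces meets the shell $B(0,2)\setminus\overline{B(0,1)}$. That shell corresponds to a subset of $B(\mathbf e,1)\subset W$.

By unique continuation, the $z^\phi$ agree on their overlaps in $\mathcal O'$. Together with $G_2^tg|_W$, they define a solution $z$ of $L_1^tz=0$ on $\mathcal O\setminus Q$, where
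$$Q=\{x:\max_i|\iota_i(x)-\iota_i(y)|\le C_1\eta\}.$$
For small $\eta$ we have $Q\subset B(y,r_0)$. Take $\zeta\in C_c^\infty(B(y,r_0))$ equal to $1$ near $Q$. One of the sets $\mathcal O^\phi$ contains $\mathcal O_\varrho$, so $(1-\zeta)z\in H_0^1(\mathcal O)$.

For $f$ as in the statement,
$$\langle g,G_2f\rangle=\langle(1-\zeta)z,f\rangle=-\langle[L_1^t,\zeta]z,\,G_1f\rangle .$$
The right side is at most $C\|g\|_2\|G_1f\|_{L^2(B(y,r_0))}$ in modulus. Take the supremum over $g$. ∎

## 7. Proof of Theorem 2

**Lemma 8.** *Let $L_1,L_2$ have the form (2.1) and be invertible on a bounded connected open set $\mathcal O$. Suppose (6.1) holds on a ball $W\Subset\mathcal O$, and let $x_0\in\partial W$. Then near $x_0$ there is a positive $\sigma\in W^{2,p}$, equal to $1$ on $W$, with $L_2\circ\sigma=\sigma L_1$.*

*Proof.* Shrink $W$, keeping $x_0$ on its boundary, until the closed ball about $x_0$ with twice its radius lies in $\mathcal O$. By (T4), choose $f_0\in C_c^\infty(W)$ such that both $h_j=G_jf_0$ are nonzero at $x_0$. If $f$ vanishes near $x_0$, the quotient $u_j=G_jf/h_j$ solves
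$$\Delta u_j=(b_j-2\nabla h_j/h_j)\cdot\nabla u_j$$
there. This drift is bounded near $x_0$.

Apply a similarity that makes $x_0=0$ and $W=B(R\mathbf e,R)$. For all large $R$, on $\overline{B(0,1/2)}$ the $h_j$ do not vanish and these drifts are bounded by $1$, and this ball misses $\operatorname{supp}f_0$. Let $\mathcal V$ consist of the pairs $(u_1,u_2)$, with $f$ as in Proposition 7.

Pass to the conformal coordinate $\iota+\mathbf e$. On a ball $U$ about $0$ depending only on $d$, the equations keep the form $\Delta u=b\cdot\nabla u$, with $|b|\le\Theta(d)$. We check the assumptions of Proposition 6 with $D=\overline{B(\mathbf e,1)}$.

- Assumption 1 follows from the choice $f=f_0$ and from (6.1).
- Assumption 2 follows from (T4), since the inversion maps balls to balls.
- The threshold $r_0$ depends only on $d$, and the change of coordinates changes the reach by a dimensional factor. So assumption 3 holds for large $R$, by Proposition 7.

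Thus $G_2f=\sigma G_1f$ near $x_0$ for all these $f$, with $\sigma=h_2/h_1$. The first-order operator $L_2\circ\sigma-\sigma L_1$ annihilates every such $G_1f$. It vanishes by the jet property in (T4). ∎

**Boundary determination.** Let $x_*\in\Gamma$. Take $\phi_n\in H_c^{1/2}(\Gamma)$ of norm one, with supports shrinking to $x_*$. Let $u_{j,n}$ be the solution of $\mathcal L_ju=0$ with trace $\phi_n$.

These solutions tend to zero weakly in $H^1$, hence strongly in $L^{2p/(p-1)}$. By Caccioppoli's inequality they also tend to zero in $H^1$ away from $x_*$. Testing each equation with the other solution gives
$$\langle\Lambda_j\phi_n,\phi_n\rangle=a_j(x_*)\int\nabla u_{1,n}\cdot\nabla u_{2,n}+o(1).$$
The left side also equals $\int a_j|\nabla u_{j,n}|^2+o(1)$, which stays away from zero. Hence $a_1(x_*)=a_2(x_*)$.

**Enlarging the domain.** Let $B_*$ be a small ball centred at $x_*$ with $\overline{B_*}\cap\partial\Omega\subset\Gamma$. Put $\mathcal O=\Omega\cup B_*$ and $W_1=B_*\setminus\overline\Omega$. Extend $\mathbf B_j$ and $c_j$ by zero. Extend both $a_j$ by one fixed positive Lipschitz extension of $a_1$.

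Both Dirichlet problems on $\mathcal O$ are uniquely solvable when $B_*$ is small. Otherwise, as $B_*$ shrinks, a subsequence of normalized null solutions would converge to a nonzero null solution in $H_0^1(\Omega)$.

The operators $L_j=a_j^{-1}\mathcal L_j$ have the form (2.1), with
$$b_j=(\mathbf B_j-\nabla a_j)/a_j,\qquad q_j=c_j/a_j .$$
Let $G_j$ be their inverses on $\mathcal O$. For $f\in C_c^\infty(W_1)$, the trace of $G_1f$ on $\partial\Omega$ lies in $H_c^{1/2}(\Gamma)$. Replace $G_1f$ inside $\Omega$ by the $\mathcal L_2$-solution with the same trace. By the hypothesis on $\Lambda_j$, the result solves $L_2u=f$ in $\mathcal O$. Hence $G_1f=G_2f$ on $W_1$.

**Continuation.** Fix a ball $W_0\Subset W_1$, and consider the pairs $(u_1,u_2)=(G_1f,G_2f)$ with $f\in C_c^\infty(W_0)$. Take the open set of points near which $u_1\tilde u_2=u_2\tilde u_1$ for every two pairs. Let $\mathcal A$ be its component containing $\overline{W_0}$.

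By (T4), at each point of $\mathcal O$ some pair has both entries nonzero. So $\kappa=u_2/u_1$ defines a positive function in $W^{2,p}_{\rm loc}(\mathcal A)$, independent of the pair and equal to $1$ on $W_0$. The jet property gives $L_2\circ\kappa=\kappa L_1$ on $\mathcal A$.

For $g\in C_c^\infty(\mathcal A)$, both $G_1^tg$ and $\kappa G_2^t(g/\kappa)$ solve $L_1^tv=g$ in $\mathcal A$. They agree on $W_0$, because $u_2=\kappa u_1$ for all pairs. So they agree on $\mathcal A$. Equivalently,
$$G_2(\kappa f)=\kappa G_1f\ \text{ on }\mathcal A\qquad(f\in C_c^\infty(\mathcal A)).\tag{7.1}$$

Suppose $\mathcal A\ne\mathcal O$. Then there are a ball $W\subset\mathcal A$ with $W\Subset\mathcal O$ and a point $x_0\in\partial W\setminus\mathcal A$. Choose a pair whose entries are nonzero at $x_0$. Its quotient extends $\kappa$ across $x_0$. So, after shrinking $W$, there is a positive $\tilde\kappa$ with $\tilde\kappa-1\in W^{2,p}$ compactly supported and $\tilde\kappa=\kappa$ on $W$.

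By (7.1), Lemma 8 applies to $L_1$ and $\tilde\kappa^{-1}L_2\circ\tilde\kappa$. For every pair, $u_2-\tilde\kappa\sigma u_1$ then solves $L_2v=0$ on a fixed ball about $x_0$, and it vanishes on the part of that ball in $W$. So it vanishes on the whole ball. This gives $x_0\in\mathcal A$, a contradiction.

Therefore $\mathcal A=\mathcal O$. This proves (1.1), with $\kappa=1$ on $W_1$.

**Fixing the gauge.** On $\mathcal O$, the relation $L_2\circ\kappa=\kappa L_1$ reads
$$b_2-b_1=2\nabla\log\kappa,\qquad-\Delta\kappa+b_2\cdot\nabla\kappa=(q_1-q_2)\kappa .\tag{7.2}$$

- If $a$ and $\mathbf B$ are shared, the first equation gives $\kappa=1$.
- If $a$ and $c$ are shared, unique continuation for $\kappa-1$ in the second equation gives $\kappa=1$.
- If $\mathbf B$ and $c$ are shared, put $\tau=\log(\kappa^2a_2/a_1)$ and $\gamma=a_2^{-1}-a_1^{-1}$. Then
$$\Delta\tau=\operatorname{div}(\gamma\mathbf B),\qquad\Delta\kappa=b_2\cdot\nabla\kappa+c\kappa\gamma .$$
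Here $\gamma=a_1^{-1}(\kappa^2e^{-\tau}-1)$ is a combination of $\tau$ and $\kappa-1$ with locally bounded coefficients. So $(\tau,\kappa-1)$ locally solves a system of class (C), and it vanishes on $W_1$. Hence $\kappa=1$ and $a_1=a_2$.

In each case (7.2) shows that all three coefficients coincide. ∎

## 8. Proof of Theorem 1, and sharpness

Let $\Lambda_j(\lambda)$ be the Dirichlet-to-Neumann map of $\mathcal L_j+\lambda\rho_j$. Choose $\theta_0\in(\pi/2,\pi)$ with $\alpha_j\theta_0<\pi$ for $j=1,2$. Let $|\arg s|\le\theta_0$ with $|s|$ large, and put $\lambda=s^{\alpha_j}$. After multiplication by $e^{-i\arg\lambda/2}$, the form of $\mathcal L_j+\lambda\rho_j$ is uniformly coercive on $H^1$. Hence $\Lambda_j(s^{\alpha_j})$ is holomorphic and $O(|s|^4)$ in this region.

Its inverse Laplace transform $\mathcal K_j$ is an operator-valued distribution supported in $t\ge0$. Deforming the contour to the rays $\arg s=\pm\theta_0$ shows that $\mathcal K_j$ is real analytic for $t>0$. The measured flux is $\mathcal K_j*\Phi$.

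Fix $g\in H_c^{1/2}(\Gamma)$ and put
$$J_k=\big\langle(\mathcal K_1-\mathcal K_2)*(\vartheta_kf_k),\,g\big\rangle .$$
This smooth function vanishes for $t\le t_{2k-2}$. It is analytic for $t>t_{2k-1}$, because $\vartheta_k'$ is supported in $[0,t_{2k-1}]$. The hypothesis gives $J_1+\dots+J_k=0$ on $(0,t_{2k})$. By induction, every $J_k$ vanishes identically.

Take Laplace transforms. Since $\hat\vartheta_k(s)>0$ for $s>0$, the spanning property of the $f_k$ gives
$$\langle\Lambda_1(s^{\alpha_1})f,g\rangle=\langle\Lambda_2(s^{\alpha_2})f,g\rangle\qquad(f,g\in H_c^{1/2}(\Gamma))$$
for all large real $s$.

Apply Theorem 2 with the potentials $c_j+s^{\alpha_j}\rho_j$ and a fixed $x_*$. The first equation of (7.2), together with $\kappa(x_*)=1$, shows that $\kappa|_\Omega$ does not depend on $s$. By the second equation,
$$s^{\alpha_1}\rho_1/a_1-s^{\alpha_2}\rho_2/a_2$$
does not depend on $s$ either. Since $\rho_j/a_j>0$, this forces $\alpha_1=\alpha_2$ and $\rho_1/a_1=\rho_2/a_2$. The terms containing $s$ then cancel in (7.2), which proves (1.1).

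If $\rho$ is shared, so is $a$. Thus any shared pair other than $\{\rho,a\}$ gives two shared coefficients among $a,\mathbf B,c$. The gauge-fixing argument of Section 7 gives the third, and then $\rho_1=\rho_2$. ∎

**The exceptional pair is necessary.** Let $\kappa>0$ with $0\ne\kappa-1\in C_c^\infty(\Omega)$. Replacing $\mathcal L$ by $\kappa\mathcal L\circ\kappa^{-1}$ preserves $\rho$, $a$ and all boundary data, but changes $\mathbf B$.

**Disjoint input and observation sets do not suffice in general.** This example uses the mechanism of [DKN]. On $\Omega=\{1<|x|<2\}$, put $\tau=\log|x|\in(0,T)$ with $T=\log2$. Take
$$a=|x|^{2-d},\qquad\rho=|x|^{-d},\qquad\mathbf B=0,\qquad c=|x|^{-d}V(\tau),$$
with $V\ge0$ smooth. The equation becomes
$$\partial_t^\alpha u-u_{\tau\tau}-\Delta_{S^{d-1}}u+Vu=0.$$
Prescribe data on the outer sphere and measure the flux on the inner sphere. After Laplace transformation, this map acts on spherical harmonics of degree $\ell$ by the factor $-1/Y(T)$, where
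$$Y''=\big(V+s^\alpha+\ell(\ell+d-2)\big)Y,\qquad Y(0)=0,\quad Y'(0)=1 .$$
By constancy of the Wronskian, $Y(T)$ is unchanged when $V(\tau)$ is replaced by $V(T-\tau)$. So any asymmetric $V$ gives two different potentials with the same data for every input on the outer sphere.
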